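# SHARPNESS OF THE PHASE TRANSITION FOR GAUSSIAN FREE FIELD LEVEL SETS ON TRANSITIVE GRAPHS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that level-set percolation of the Gaussian free field has a sharp phase transition on every transient vertex-transitive graph: at each level other than the critical level $h_*$, the volume of a finite cluster has a stretched exponential tail. If the graph has polynomial growth, we also prove that $\bar h=h_*=h_{**}$. The regime of strong supercriticality, which Drewitz, Prévost and Rodriguez exhibited near level zero, thus fills the whole supercritical phase. This extends the theorem of Duminil-Copin, Goswami, Rodriguez and Severo beyond $\mathbb Z^d$.

## 1 Introduction

This article studies the *sharpness* of percolation transitions in the presence of slowly decaying correlations. A transition is sharp if a single critical point separates two well-behaved phases, with no interval of levels at which large finite clusters are frequent. For the level sets of the Gaussian free field, our main result can be put informally as follows:

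$$\text{on every transient transitive graph, finite clusters are tiny at all non-critical levels.}\tag{1.1}$$

To be precise, let $G$ be an infinite, connected, locally finite, vertex-transitive graph with unit weights, on which simple random walk is transient. Examples are

$$\begin{aligned}&\mathbb Z^d,\ d\ge3,\text{ with any finite generating set; Heisenberg groups;}\\&\text{groups of intermediate growth; lamplighter groups; nonamenable transitive graphs.}\end{aligned}\tag{1.2}$$

Let $\varphi$ be the centered Gaussian field whose covariance is the Green function $g$. Put $E^{\ge h}=\{x:\varphi_x\ge h\}$, let $\mathcal C^h$ be the cluster of a fixed vertex $o$ in $E^{\ge h}$, and set
$$h_*=\inf\{h:\mathbb P(|\mathcal C^h|=\infty)=0\}.$$
The study of $h_*$ goes back to [4] and [18].

**Theorem 1.1.** *For every $h\ne h_*$ there are $c,C\in(0,\infty)$ such that*
$$\mathbb P(n\le|\mathcal C^h|<\infty)\le Ce^{-n^c}\qquad\text{for all }n\ge1.\tag{1.3}$$
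*If $h<h_*$ and $G$ does not have polynomial growth, then $c$ can be any number in $(0,1)$.*

On graphs of polynomial growth, two further parameters are in use. Following Drewitz, Prévost and Rodriguez [8], say that $\varphi$ *strongly percolates* above level $h$ if, for all $M\ge1$,

$$\mathbb P\big(E^{\ge h}\cap B(o,M)\text{ has no component of diameter}\ge M/5\big)\le Ce^{-M^c},\tag{1.4}$$

$$\mathbb P\left(\begin{array}{c}\text{two components of }E^{\ge h}\cap B(o,M)\text{ of diameter}\ge M/10\\ \text{are not connected in }E^{\ge h}\cap B(o,2M)\end{array}\right)\le Ce^{-M^c}.\tag{1.5}$$

(In [8] the connection may use a larger ball, which is a weaker requirement.) Let $\bar h$ be the supremum of the $h$ such that $\varphi$ strongly percolates above every level below $h$, and let
$$h_{**}=\inf\Big\{h:\liminf_{M\to\infty}\mathbb P\big(B(o,M)\leftrightarrow\partial B(o,2M)\text{ in }E^{\ge h}\big)=0\Big\}.$$
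Then $\bar h\le h_*\le h_{**}$, see [8].

**Theorem 1.2.** *If $G$ has polynomial growth, then $\bar h=h_*=h_{**}$.*

The main result of [8] for the free field is that $\bar h>0$ on a class of graphs containing all transient Cayley graphs of polynomial growth. Theorem 1.2 was proved for the nearest-neighbor lattice $\mathbb Z^d$ by Duminil-Copin, Goswami, Rodriguez and Severo [10]. As noted in [8], their theorem does not cover the other graphs of that class. Subcritical sharpness for a large family of Gaussian fields on $\mathbb Z^d$ and $\mathbb R^d$ is due to Muirhead [15].

For Bernoulli percolation, supercritical sharpness was proved by Contreras, Martineau and Tassion [6] in polynomial growth, and recently by Diskin, Easo, Radhakrishnan, Sudakov and Tassion [7] on all transitive graphs. Theorem 1.1 reaches the generality of [7] for a strongly correlated model.

We now outline the proof for $h<h_*$. From [7] we take the idea of growing clusters one at a time, from open seeds placed midway between two targets. In [7], each new cluster sees an independent configuration. Here it sees a field biased by all earlier explorations. The explored region is arbitrarily large, so it contains many places where the long-range part of the field is very negative. A new cluster could be stopped precisely at those places.

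Two devices resolve this. The first is a family of rare open balls, called *hubs*, which are added to the level set and later traded for a small change of level (Proposition 3.2). The second is that the exploration never reads the field itself. It reads a copy that has been slightly lowered around some of the hubs. By Bayes' rule, a depression in this copy is then very likely to signal a hub (Lemma 4.2). The places that obstruct a new cluster are therefore likely to glue it to the old ones.

Section 2 fixes the framework. Section 3 introduces hubs, and Section 4 contains the exploration. Sections 5 and 6 draw the consequences in superpolynomial and polynomial growth, respectively. Section 7 treats $h>h_*$, and Section 8 assembles the proofs.

Constants $c,C\in(0,\infty)$ may change from place to place. They may depend on $G$ and on previously fixed parameters, such as levels.

## 2 Basic setup and first properties

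Write $\Delta$ for the degree, $B(A,r)$ for the closed $r$-neighborhood of $A$ in the graph distance, and $b(r)=|B(o,r)|$. Let $\partial A$ be the set of vertices outside $A$ with a neighbor in $A$. Let $P$ be the transition matrix of the lazy simple random walk, so that $g=(2\Delta)^{-1}\sum_{t\ge0}P^t$.

By theorems of Gromov, Trofimov, Varopoulos, and Coulhon and Saloff-Coste (see [20, Sections 5 and 14]), one of the following holds.

* **(P)** $b(r)\asymp r^d$ for an integer $d\ge3$, and $G$ is quasi-isometric to a Cayley graph of a nilpotent group. Hence $G$ has one end, and there is $t_0$ such that every cycle is a sum modulo 2 of cycles of length at most $t_0$.
* **(S)** $b(r)/r^d\to\infty$ for every $d$.

Moreover, for the given $d$ in case (P) and for every $d$ in case (S),
$$|\partial A|\ge c|A|^{1-1/d}\quad(A\text{ finite}),\qquad P^t(x,y)\le C(t+1)^{-d/2}.\tag{2.1}$$
In case (S) we always take $d\ge8$. Let $\mathrm{cut}(S)$ be the least size of a vertex set that meets every infinite self-avoiding path from the finite set $S$. By (2.1), $\mathrm{cut}(S)\ge c|S|^{1-1/d}$.

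A *chain* is a sequence of vertices with consecutive distances at most $t_0+2$. The proof of the next lemma follows Timár [19].

**Lemma 2.1.** *Assume (P).*

*(i) For finite $A$, $\operatorname{diam}A\le C(1+\operatorname{diam}\partial A)^{3/2}$.*

*(ii) If $W$ and $W^c$ are connected, any two vertices of $\partial W$ are joined by a chain in $\partial W$.*

*(iii) Let $\gamma\subset W$ and $\gamma'\subset W^c$ be connected sets of diameter at least $R$, and let $\pi$ be a path joining them. Then $\partial W$ contains a chain that starts on $\pi$ and has diameter at least $cR^{2/3}-C$.*

*Proof.* If a vertex of $A$ has distance $D$ from $\partial A$, then (2.1) gives $cD^{d-1}\le|\partial A|\le C(1+\operatorname{diam}\partial A)^d$. This implies (i).

Split the edge boundary of $W$ into classes, by linking edges at distance at most $t_0$. A cycle of length at most $t_0$ meets each class $\Sigma$ in an even number of edges, and hence so does every cycle. Thus $\Sigma$ is the edge boundary of a set $A$. In (ii), $A$ must be $W$ or $W^c$, so there is only one class. In (iii), take a class that $\pi$ crosses an odd number of times. If it is infinite, we are done. Otherwise $A$ can be taken finite, since $G$ has one end. Then $A$ contains $\gamma$ or $\gamma'$, and (i) applies. ∎

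We use the finite-range decomposition of [9]. For a vertex $x$ and an edge $e$, put $N(x,e)=(2\Delta)^{-1/2}1\{x\in e\}$, so that $P=NN^T$. Define
$$q(x,(2k,y))=(2\Delta)^{-1/2}P^k(x,y),\qquad q(x,(2k+1,e))=(2\Delta)^{-1/2}(P^kN)(x,e).$$
An index $i=(t,\cdot)$ has *scale* $j$, written $i\in I_j$, if $2^j\le t+1<2^{j+1}$. It is *located* at $y$, or at a chosen endpoint of $e$. It *affects* $x$ if $q(x,i)>0$. With $Z_i$ independent standard Gaussian variables, we realize the field as
$$\varphi=\sum_{j\ge0}\psi_j,\qquad \psi_j(x)=\sum_{i\in I_j}q(x,i)Z_i.$$
Write $\varphi^{\le m}$ and $\varphi^{>m}$ for the sums over $j\le m$ and $j>m$. An index of scale $j$ affects only vertices within distance $2^j$ of its location. By (2.1),
$$\sum_{i\in I_j}q(x,i)\le2^j,\qquad\sum_{i\in I_j}q(x,i)\max_vq(v,i)\le s_j:=C2^{-(d/2-1)j}.\tag{2.2}$$
In particular $\operatorname{Var}\psi_j(x)\le s_j$. Put
$$a_j=2^{-j/20},\qquad e_m=\sum_{j>m}a_j,\qquad p_j=\exp(-a_j^2/2s_j).$$
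Any fixed partial sum of $\psi_j(x)$ exceeds $a_j$ with probability at most $p_j$, and
$$p_j\le\exp(-c2^{2j/5})\ \text{ in case (P)},\qquad p_j\le\exp(-c2^{2.9j})\ \text{ in case (S)}.\tag{2.3}$$

Since $q\ge0$, the Harris inequality applies to increasing events of these fields. For $h<h_*$ there is almost surely an infinite cluster, by Kolmogorov's zero-one law. In case (P) it is unique, by the Burton–Keane theorem for invariant insertion-tolerant percolation on amenable transitive graphs [14, Chapter 7].

The field $\psi_0$ is i.i.d. Let $\hat\varphi=\varphi-\psi_0$ and, for $\varepsilon>0$, let $\mathcal G=\sigma(\hat\varphi,\varphi\vee(h+\varepsilon))$. Given $\mathcal G$, the set $E^{\ge h}$ is an independent site percolation, and
$$\mathbb P(x\in E^{\ge h}\mid\mathcal G)\ge c\exp\big(-C(\hat\varphi_x)_-^2\big).\tag{2.4}$$
Indeed, for Gaussian $\xi$, the probability $\mathbb P(\xi\ge u\mid\xi<u+\varepsilon)$ decreases in $u$ and is at least $\mathbb P(u\le\xi<u+\varepsilon)$.

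**Lemma 2.2.** *Let $\omega$ be an independent site percolation, $K$ a set, and $\mathcal D$ a family of disjoint finite sets. Suppose that $\mathbb P(x\leftrightarrow K\text{ in }\omega\cap D)\ge\rho$ whenever $x\in D\in\mathcal D$. Let $\mathcal C$ be the cluster of a given vertex in the restriction of $\omega$ to a given set. The probability that $\mathcal C$ meets at least $k$ members of $\mathcal D$, and is joined to $K$ inside none of them, is at most $(1-\rho)^k$.*

*Proof.* Explore $\mathcal C$. Just before the first vertex $x$ of a set $D$ is examined, reveal $\omega\cap D$. With conditional probability at least $\rho$, the vertex $x$ is open, hence in $\mathcal C$, and is joined to $K$ in $D$. ∎

## 3 Hubs and the cost of bridging

**Definition 3.1.** Let $1\le r\le2^m$. The *hub* of type $(r,m)$ at $v$ is the ball $B(v,r)$. Its *range* is $B(v,2^m)$. It is *valid* if $\psi_j\ge-a_j$ on its range for all $j>m$. Its *cost* at level $h$ is $\Gamma_h(r,m)=b(2^{m+1})^4/\tau_h(r,m)$, where
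$$\tau_h(r,m)=\min_{x,y\in B(o,r)}\mathbb P\big(x\leftrightarrow y\text{ in }\{\varphi^{\le m}\ge h+e_m\}\cap B(o,2^m)\big).$$

Consider types $(r_k,m_k)$ with rates $\beta_k\le1/2$, each value of $m_k$ occurring finitely often. Each hub of the $k$-th type is *present* with probability $\beta_k$, independently of everything else. For $U\subset G$, let $\omega_U^h$ be the union of $E^{\ge h}\cap U$ and of the present valid hubs whose range lies in $U$.

The next result is an interpolation in the style of Aizenman and Grimmett [2]. It plays the role of the bridging lemma of [10].

**Proposition 3.2.** *Let $\eta=4\sum_k\beta_k\Gamma_h(r_k,m_k)$. For all sets $U,A,A'$,*
$$\mathbb P(A\leftrightarrow A'\text{ in }\omega_U^h)\le\mathbb P(A\leftrightarrow A'\text{ in }E^{\ge h-\eta}\cap U).$$

*Proof.* By monotone convergence, assume that $U$ is finite, and keep only the finitely many types that fit in $U$. Put $\tau_k=\tau_h(r_k,m_k)$ and $c_k=4\beta_kb(2^{m_k+1})^3/\tau_k$. For $u\in[0,1]$, let $\mathbb P_u$ be the law under which the rates are $u\beta_k$, and each $Z_i$ of scale $j$ affecting $U$ has mean $(1-u)\sum_{k:m_k\ge j}c_k$.

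The event $\mathcal A=\{A\leftrightarrow A'\text{ in }\omega^h_U\}$ is increasing in all variables. Under $\mathbb P_0$ there are no hubs, and by (2.2) the field is raised by at most $\eta$. So it suffices to show that $\mathbb P_u(\mathcal A)$ is nonincreasing in $u$. Let $\partial_i\ge0$ be its derivative with respect to the mean of $Z_i$.

Fix a hub $(k,v)$ with range in $U$. Let $V$ be the set of indices of scale at most $m_k$ that affect its range. Let $\mathcal F$ be generated by all variables other than $(Z_i)_{i\in V}$, including the hub variables, and put $p=\mathbb P_u(\mathcal A\mid\mathcal F)$.

For $x,y\in B(v,r_k)$, let $\mathcal A_{xy}$ be the increasing event that there are paths from $A$ to $x$ and from $y$ to $A'$, lying in $\omega^h_U$ except possibly at $x$ and at $y$, respectively. If $\mathcal A$ fails but would occur with the hub present, then the hub is valid and some $\mathcal A_{xy}$ occurs.

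Validity of the hub is $\mathcal F$-measurable. When it holds, $x$ and $y$ are joined in $E^{\ge h}\cap U$ with conditional probability at least $\tau_k$. The Harris inequality then gives $p\ge\tau_k\mathbb P_u(\mathcal A_{xy}\mid\mathcal F)$, whence
$$\mathbb P_u(\mathcal A_{xy}\setminus\mathcal A\mid\mathcal F)\le\min(p/\tau_k,1-p)\le2p(1-p)/\tau_k.$$
The standard normal distribution function satisfies $\Phi(1-\Phi)\le\Phi'$. The Efron–Stein inequality therefore yields $\mathbb E_u[p(1-p)]\le\sum_{i\in V}\partial_i$.

By Russo's formula, the hub contributes at most $4\beta_kb(r_k)^2\tau_k^{-1}\sum_{i\in V}\partial_i$ to $\frac d{du}\mathbb P_u(\mathcal A)$. A given index lies in $V$ for at most $b(2^{m_k+1})$ centers $v$. Hence the total contribution of the hubs is offset by that of the means. ∎

**Lemma 3.3.** *(i) For every $h$, if $r\le2^m<2r$ then $\Gamma_h(r,m)\le e^{Cr}$.*

*(ii) Assume (P), and let $h<h_*$ and $k\ge1$. For every $r$ there is $m$ with $2^m\ge r$ and $\Gamma_h(r,m)\le\exp(Cr^{1/k})$.*

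*Proof.* For (i), open two geodesics to the center and use the Harris inequality.

We prove (ii) by induction on $k$, for all $h<h_*$ at once. The argument is a sprinkled variant of Cerf's bootstrap [5]. Fix $h<h_1<h_2<h_*$, a large integer $\ell$, and $r=\ell^k$. By the induction hypothesis, there are a type $(r,m)$ and a rate $\beta\ge e^{-C\ell}$ with $4\beta\Gamma_{h_2}(r,m)\le\min(1,h_2-h_1)$.

Let $n=\lceil C'/\beta\rceil\ge2^m$, with $C'$ large. Choose a radius in $(2n,3n]$ whose sphere around $o$ has at most $Cb(n)/n$ vertices, and let $U$ be the corresponding ball. Add to $E^{\ge h_2}\cap U$ the valid hubs centered in $B(o,n)$, with a rate increasing from $0$ to $\beta$.

The number of clusters meeting the sphere is at most $Cb(n)/n$. It never increases, and it drops whenever an added hub meets two such clusters. By Russo's formula, there are a rate and a center $v$ for which the hub at $v$ is valid and meets two such clusters with probability at most $C/(\beta n)$. The hub is invalid with probability $o(1)$ as $\ell\to\infty$, by (2.3).

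Let $\theta=\mathbb P(|\mathcal C^{h_2}|=\infty)$. For $y\in B(v,r)$, both $v$ and $y$ are connected to the sphere with probability at least $\theta^2$.. Thus $\mathbb P(v\leftrightarrow y\text{ in }\omega_U^{h_2})\ge\theta^2/2$. By Proposition 3.2 and transitivity,
$$\mathbb P\big(x\leftrightarrow y\text{ in }E^{\ge h_1}\cap B(x,4n)\big)\ge\theta^2/2\qquad\text{whenever }d(x,y)\le\ell^k.$$

Concatenating $2\ell$ such connections joins any two vertices of $B(o,\ell^{k+1})$ within $B(o,4n+\ell^{k+1})$, with probability at least $e^{-C\ell}$. Choose $m'$ with $\max(4n+\ell^{k+1},e^\ell)\le2^{m'}\le e^{C\ell}$. By (2.3), the probability that $\varphi^{>m'}$ exceeds $e_{m'}$ somewhere in $B(o,2^{m'})$ is negligible compared with $e^{-C\ell}$. Since $2e_{m'}\le h_1-h$, we obtain $\Gamma_h(\ell^{k+1},m')\le e^{C\ell}$. ∎

## 4 Exploration with hidden hubs

The goal of this section is the following result.

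**Proposition 4.1.** *Let $h<h_*$.*

*(i) In case (P), $\mathbb P(S\not\leftrightarrow\infty\text{ in }E^{\ge h})\le Ce^{-|S|^c}$ for every finite $S$.*

*(ii) In case (S), for $L\ge C$ and every set $F$ with $1\le|F|\le\exp(L^{7/4})$,*
$$\sum_{x\in B(F,L)}\mathbb P(x\leftrightarrow\infty\text{ in }E^{\ge h}\setminus F)\ge c\,\mathrm{cut}(F).$$

Fix $h$ and $\varepsilon>0$ with $h+3\varepsilon<h_*$. It suffices to prove both assertions at level $h-\varepsilon$.

**Parameters.** Let $\beta_j=\exp(-2^{j/5})$ in case (P), and $\beta_j=\exp(-4^j)$ in case (S). A *hub of scale $j$* has type $(10\cdot2^j,m_j)$, where $m_j$ comes from Lemma 3.3(ii) with $k=10$ in case (P), and from Lemma 3.3(i) in case (S). Put $M_j=(\Delta+2)b(2^{j+2})$. By (2.3), we can choose $j_0$ with
$$\sum_{j\ge j_0}a_j\le\varepsilon,\qquad12\sum_{j\ge j_0}\beta_j\Gamma_h(10\cdot2^j,m_j)\le\varepsilon,\qquad\sum_{j>j_0}\frac{p_j}{\beta_j}M_j\le\frac1{600}.\tag{4.1}$$

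In this section only, merge all scales $j\le j_0$ into the scale $j_0$, and replace $s_{j_0}$ by $\sum_{j\le j_0}s_j$. This does not affect the validity of hubs of scale $j\ge j_0$. Set $A_j=a_j$ for $j>j_0$, set $A_{j_0}=A$, and define
$$\lambda_j=a_j/s_j,\qquad\pi_j=\beta_j^{-1}\exp\big(-\lambda_jA_j+\lambda_j^2s_j/2\big).$$
Then $\pi_j=p_j/\beta_j$ for $j>j_0$. Choose $A>|h|$ so large that
$$\sum_{j\ge j_0}\pi_jM_j\le1/300.\tag{4.2}$$

For each $j\ge j_0$, take three independent families of hubs of scale $j$, each of rate $\beta_j$. We call them *hidden*, *fresh* and *seed* hubs. Let $\mathcal H_j$ be the set of centers of the present hidden hubs of scale $j$.

Fix finite sets $S\subset\Lambda$ and write $\bar\Lambda=\Lambda\cup\partial\Lambda$. Let $\omega$ be the union of $E^{\ge h}\setminus S$ and of all present valid hubs not contained in $S$. We will connect many vertices of $S$ to $\partial\Lambda$ in $\omega$.

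**Reading, flags and tests.** The exploration obtains information on $(Z_i)$ and $(\mathcal H_j)$ in only two ways. First, it may *read* an index $i\in I_j$, once. It then sees
$$Y_i=Z_i-w_i,\qquad w_i=\lambda_j\max\{q(v,i):v\in\mathcal H_j,\ (j,v)\text{ not yet flagged}\},\tag{4.3}$$
where $\max\emptyset=0$. A pair $(j,x)$ is *flagged*, permanently, as soon as
$$\sum_{i\in I_j\text{ read}}q(x,i)Y_i\le-A_j.$$
By (2.2) and (4.1), whatever the order of reading,
$$0\le\sum_iq(x,i)w_i\le\varepsilon\qquad\text{for all }x.\tag{4.4}$$

Second, it may *test* a flagged pair $(j,x)$. It then learns only whether $\mathcal H_j$ meets $B(x,2^{j+1})$. If not, the test *fails*. At each scale, finitely many indices will be read.

Given the history, the unread $Z_i$ are independent standard Gaussians. For $j>j_0$, the maximal inequality for Gaussian martingales shows that $(j,x)$ is ever flagged with probability at most $p_j+b(2^{j+1})\beta_j$. By the Borel–Cantelli lemma, for each $x$ only finitely many scales $j$ ever have a flag in $B(x,2^j)$.

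**Lemma 4.2.** *Suppose that $(j,x)$ is flagged, and that $d(x,x')>2^{j+1}$ for every earlier failed test $(j,x')$. Given the history, a test of $(j,x)$ fails with probability at most $\pi_j$.*

*Proof.* Condition also on all randomness other than $\mathcal H_j$ and $(Z_i)_{i\in I_j}$. The conditional law of $\mathcal H_j$ is then its prior law, weighted by
$$\prod_{i\in I_j\text{ read}}e^{-(Y_i+w_i)^2/2}$$
and by the indicator that it agrees with the earlier tests. The flags in (4.3) are determined by the history.

Let $H$ be a value of $\mathcal H_j$ that agrees with the earlier tests and misses $B(x,2^{j+1})$. Then $H\cup\{x\}$ also agrees with those tests. Adding $x$ changes $w_i$ from $0$ to $\lambda_jq(x,i)$ for the indices that affect $x$ and were read up to the flagging of $(j,x)$. It changes no other $w_i$. With sums taken over these indices, the weight is multiplied by
$$\frac{\beta_j}{1-\beta_j}\exp\Big(-\lambda_j\sum q(x,i)Y_i-\frac{\lambda_j^2}2\sum q(x,i)^2\Big)\ge\pi_j^{-1}.$$
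The map $H\mapsto H\cup\{x\}$ is injective, and the claim follows. ∎

**The state.** Between steps there is an *explored set* $X$, with $S\cup\partial\Lambda\subset X\subset\bar\Lambda$. The indices of scale $j$ that have been read are exactly those located in $B(X,2^{j+1})$. No fresh hub centered outside $X$ has been examined.

The set $X$ is partitioned into *classes*. The *root class* $X_1$ contains $\partial\Lambda$, and its other vertices are connected to $\partial\Lambda$ in $\omega$. Every other class is a singleton, or else is disjoint from $S$ and contained in one cluster of $\omega$. Put $X_2=X\setminus X_1$. Vertices of $S\cap X_1$ are called *absorbed*. Initially $X_1=\partial\Lambda$, and $X_2=S$ is split into singletons.

The *forbidden set* $\mathcal N$ consists of the centers of the seed hubs already examined, the balls $B(x',2^{j+2})$ for failed tests $(j,x')$, and the $r$-neighborhood of the absorbed vertices. The constant $r$ is chosen in Lemma 4.3.

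The following notions refer to the state at the start of a step. A vertex is *exposed* if a read index of scale $j_0$ affects it. Put
$$\chi_x(Y)=\sum_{i\text{ unread}}q(x,i)Y_i-A\,1\{x\text{ exposed}\}.$$
A vertex $x\in\Lambda\setminus X$ is *usable* if no pair $(j,x)$ is flagged and $\chi_x(Y)\ge h+\varepsilon$. Since $Z_i\ge Y_i$, the absence of flags and (4.1) show that usable vertices belong to $E^{\ge h}\setminus S$.

For $B\subset\bar\Lambda$, let $\mathcal K(B)$ be the union of $B$ and of the connected sets of usable vertices that meet or neighbor $B$. For $k\in\{1,2\}$, a vertex $x\in\mathcal K(B)$ is a *contact with $X_k$* in either of two cases:

* $x\in X_k$;
* $x\notin X$ and, for some scale $j$, $d(x,X_k)\le2^{j+2}$ and either the fresh hub of scale $j$ at $x$ is present, or a pair $(j,x')$ with $d(x,x')\le1$ is flagged.

Define $\mathcal K^Z(B)$ and its contacts in the same way, with the condition on $\chi_x(Y)$ replaced by $\chi_x(Z)\ge h+2\varepsilon$. By (4.4), $\mathcal K^Z(B)\subset\mathcal K(B)$. Let $\mathcal A_k(B)$ be the event that $\mathcal K^Z(B)$ has a contact with $X_k$. It is increasing in $B$, in the unread $Z_i$, and in the fresh hubs outside $X$.

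Call $v\in\bar\Lambda$ a *midpoint* if both events $\mathcal A_k(B(v,r)\cap\bar\Lambda)$ have conditional probability at least $0.99$ given the history.

**Lemma 4.3.** *There is $r$, independent of $S$, $\Lambda$ and the state, such that every path in $\bar\Lambda$ from an unabsorbed vertex of $S$ to $\partial\Lambda$ contains a midpoint.*

*Proof.* All probabilities are conditional on the history. Let
$$\delta=\mathbb P\big(B(o,r-1)\not\leftrightarrow\infty\text{ in }E^{\ge h+3\varepsilon}\big)$$
for an independent free field, so that $\delta\to0$ as $r\to\infty$. Let $v\in\bar\Lambda$ and $B=B(v,r-1)\cap\bar\Lambda$. We claim that, for a constant $\alpha\in(0,1]$ not depending on $r$,
$$\mathbb P\big(\mathcal A_1(B)^c\cap\mathcal A_2(B)^c\big)\le\delta^\alpha.\tag{4.5}$$
We may assume that $B\cap X=\emptyset$, in which case $B=B(v,r-1)$.

Build a free field $\varphi'$ from the unread $Z_i$ and from independent copies $Z_i'$ at the read indices. Let $\mathcal Q_{j,x}$ be the event that $\sum_{i\in I_j\text{ read}}q(x,i)Z_i'$ is at most $a_j$ if $j>j_0$, and at most $-A1\{x\text{ exposed}\}$ if $j=j_0$.

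These events are decreasing in $Z'$, and they are certain when $d(x,X)>3\cdot2^j$. They have probability at least $1-p'_j$, where $p'_j=p_j$ for $j>j_0$ and $p'_{j_0}<1$ is a constant. The latter holds because the positive values of $q$ at scale $j_0$ are bounded below. On $\bigcap_j\mathcal Q_{j,x}$ we have $\varphi'_x\le\chi_x(Z)+\varepsilon$.

Let $\mathcal E$ be the event that no vertex within distance one of $\mathcal K^Z(B)$ is flagged at any scale. A flag of scale $j$ lies within distance $3\cdot2^j$ of $X$, so there is a contact if $\mathcal E$ fails.

On $\mathcal E$, each $x\in\partial\mathcal K^Z(B)$ satisfies $\chi_x(Z)<h+2\varepsilon$. This includes $x\in X$, where $\chi_x=-A$. If all $\mathcal Q_{j,x}$ occur for these $x$, then $B$ is not connected to infinity in $\{\varphi'\ge h+3\varepsilon\}$.

Let $n_j=|\mathcal K^Z(B)\cap B(X,2^{j+2})|$. The Harris inequality for $Z'$ gives
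$$\mathbb E\Big[1_{\mathcal E}\prod_j(1-p_j')^{\Delta n_j}\Big]\le\delta.$$
The left side of (4.5) equals $\mathbb E[1_{\mathcal E}\prod_j(1-\beta_j)^{n_j}]$. Since $p_j/\beta_j\to0$, there is $\alpha\in(0,1]$ with $1-\beta_j\le(1-p_j')^{\alpha\Delta}$ for all $j$. Jensen's inequality proves (4.5).

Choose $r$ with $\delta^{\alpha/2}\le0.01$. By the Harris inequality, each $v$ has a *type* $k$ with $\mathbb P(\mathcal A_k(B))\ge0.99$. Vertices of $X_k$ have type $k$. So the path contains adjacent vertices of types 2 and 1, and each of them is a midpoint. ∎

Fix $j_1\ge j_0$ with $2^{j_1}\ge r$.

**One step.** The exploration performs the following operations.

1. Examine the seed hubs of scale $j_1$ at the midpoints outside $\mathcal N$, one at a time, until one is present. Call its center $v$. If none is found, abort.

2. Explore $\mathcal K=\mathcal K(B(v,r)\cap\bar\Lambda)$. Then read, at each scale $j$, all remaining indices located in $B(\mathcal K,2^{j+1})$. Examine the fresh hubs centered in $\mathcal K\setminus X$.

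3. *Patch* $(v,j_1)$, as defined below. If $\mathcal K$ has contacts with both $X_1$ and $X_2$, choose one of each, and patch $(x,j)$ for each chosen contact $x\notin X$, where $j$ is its scale. Stop patching at the first failed test.

To patch $(x,j)$, let $l$ be the largest scale at which some $(l,x')$ with $d(x,x')\le2^l$ is now flagged. If $l\ge j$, test such a pair. If $l<j$, or if there is no such scale, do nothing; in this case a fresh or seed hub of scale $j$ is known to be present at $x$.

We record two properties of patches.

*Lemma 4.2 applies to every test.* The vertex $x$ lies outside $B(x'',2^{l+2})$ for each earlier failed test $(l,x'')$. For the seed, this is because $v$ was not forbidden. For a contact, it is because the part of that ball in $\bar\Lambda$ was added to $X$, see operation 4 below. Thus $d(x',x'')>2^{l+1}$.

*Unless its test fails, a patch shows that $B(x,2^{j+2})\subset\omega$.* There is a present hub of scale $j'=\max(l,j)$ centered within distance $3\cdot2^{j'}$ of $x$, and it contains that ball. For $j''>m_{j'}$, its range lies in $B(x,2^{j''})$. All indices of scale $j''$ affecting this last ball have been read, and the ball has no flag of scale $j''$. Since $Z_i\ge Y_i$, the hub is valid.

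It remains to see that the hub is not contained in $S$. This is clear for a contact $x\notin X$. For the seed, if $B(v,r+1)\subset S$, a contact with $X_1$ would require an absorbed vertex in $B(v,r)$. Then the midpoint $v$ would have been forbidden.

4. Update the state according to the following three cases, add $\mathcal K$ to $X$, and read the indices required by the new $X$.

   * *A test $(l,x')$ failed.* Add $B(x',2^{l+2})\cap\bar\Lambda$ to $X$ as well. If the seed was patched successfully, the new vertices of $\mathcal K$ form one class. Otherwise $l\ge j_1$, and we make a class of each of the at most $\Delta b(r)$ components of $\mathcal K\setminus B(v,r)$. All other new vertices become singletons. At most $M_l$ classes are created.
   * *No test failed, but a contact is missing.* The new vertices form one class.
   * *Otherwise the step is a success.* The cluster of $\omega$ containing $\mathcal K$ meets both $X_1$ and $X_2$. Merge the new vertices, and one class of $X_2$ met by that cluster, into the root class.

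**Lemma 4.4.** *There is $c>0$ such that, if $\mathrm{cut}(S)$ is large, then with probability at least $1/2$ at least $c\,\mathrm{cut}(S)$ vertices of $S$ are connected to $\partial\Lambda$ in $\omega$. In case (P) the probability is at least $1-Ce^{-|S|^c}$. The constants do not depend on $\Lambda$.*

*Proof.* Run $n=\lfloor\mathrm{cut}(S)/(2\beta_{j_1}^{-1}+b(r)+1)\rfloor$ steps, stopping on abortion. Let $N$ count the steps with a missing contact. Let $D$ be the sum of $M_l$ over the failed tests. Consider the events:

* (a) $N>n/10$;
* (b) $D>n/10$;
* (c) more than $2n/\beta_{j_1}$ seed hubs are examined.

Suppose that none occurs. Then $|\mathcal N|<\mathrm{cut}(S)$ throughout. By Lemma 4.3, the midpoints and the absorbed vertices together separate $S$ from infinity. So there is always a midpoint outside $\mathcal N$, and the exploration does not abort. It has at least $n-N-D$ successes and creates at most $N+D$ classes. Hence at least $n/2$ of the original singletons of $S$ are absorbed.

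Each step misses a contact with conditional probability at most $0.02$. Thus (a) has probability at most $e^{-cn}$, and so does (c). By Lemma 4.2, each step has a failed test of scale $l$ with conditional probability at most $3\pi_l$. By (4.2), the increments of $D$ have conditional mean at most $1/100$, so (b) has probability at most $1/10$.

In case (P), Azuma's inequality shows that the scales with $M_l\le n^{1/4}$ contribute more than $n/10$ to $D$ with probability at most $e^{-c\sqrt n}$. A test fails at another scale with probability at most
$$3n\sum_{l:M_l>n^{1/4}}\pi_l\le Ce^{-n^c}.\qquad∎$$

*Proof of Proposition 4.1.* Since $\omega\subset\omega_G^h$, Lemma 4.4, Proposition 3.2 and (4.1) give (i) at level $h-\varepsilon$, upon letting $\Lambda\uparrow G$.

For (ii), take $S=B(F,L)$. If a hub is not contained in $S$ and its range meets $F$, then its scale $j$ satisfies $2^j\ge cL$. Some such hub is present with probability at most $|F|e^{-cL^2}\le1/4$. If none is present, then $\omega\subset\omega^h_{G\setminus F}$. Lemma 4.4 therefore gives
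$$\sum_{x\in S}\mathbb P\big(x\leftrightarrow\partial\Lambda\text{ in }\omega^h_{G\setminus F}\big)\ge c\,\mathrm{cut}(F).$$
Apply Proposition 3.2 to each term and let $\Lambda\uparrow G$. ∎

## 5 Finite clusters in superpolynomial growth

We show that a large finite cluster comes close, in many places, to an infinite cluster of a higher level, and that this is unlikely. For Bernoulli percolation, this way of concluding appears in [13] and [7].

**Proposition 5.1.** *Assume (S) and $h<h_*$. There is $C$ such that, for every small $\eta>0$ and all $n\ge n_0(\eta)$,*
$$\mathbb P(|\mathcal C^h|=n)\le\exp(-n^{1-C\eta}).$$

Take $d\ge10/\eta$ in (2.1), and put $L=\lceil(\log n)^{2/3}\rceil$ and $J=\lfloor\log_2L\rfloor$. Then $b(10L)=n^{o(1)}$. To *query* a vertex means to reveal all $Z_i$ that affect it.

**Lemma 5.2.** *Consider an adaptive procedure making at most $n^2$ queries. Let $D$ be the set of $x$ such that, at the end, the revealed part of $\psi_j(x)$ is below $-a_j$ for some $j>J$. Then, for large $n$,*
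$$\mathbb P(|D|>n^{1-\eta}\log_2n)\le\exp(-n^{1-3\eta}).$$

*Proof.* Fix $j>J$. Just before an index of scale $j$ is revealed, append to a list the vertices that it affects and that are not yet listed. The list has length at most $N_j=n^2b(2^{j+1})\le p_j^{-1/4}$.

Fix $k$ positions in the list. The sum of the revealed parts of $\psi_j$ at these positions is the final value of a martingale with conditionally Gaussian increments. Since $q\ge0$, its predictable quadratic variation is at most
$$V=\sum_{x,y}\operatorname{Cov}(\psi_j(x),\psi_j(y)),$$
where $x,y$ run over the $k$ listed vertices. So the probability that the sum is below $-ka_j$ while $V\le2ks_j$ is at most $p_j^{k/2}$.

The row sums of the covariance of $\psi_j$ are at most $2^j$. Averaging over subsets shows that any $m\ge2$ vertices contain $k=\lceil(m-1)s_j2^{-j}\rceil$ vertices with $V\le2ks_j$. Hence scale $j$ contributes at least $m$ vertices to $D$ with probability at most
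$$N_j^kp_j^{k/2}\le p_j^{k/4}\le\exp\big(-(m-1)2^{-1.1j}/8\big).$$
Use this with $m=\lceil n^{1-\eta}\rceil$ when $2^j\le n^\eta$. The larger scales contribute a vertex with probability at most $\sum_{2^j>n^\eta}N_jp_j\le e^{-n}$. ∎

*Proof of Proposition 5.1.* Fix $\varepsilon$ with $h+2\varepsilon<h_*$. Let $K$ be the union of the infinite clusters of $E^{\ge h+\varepsilon}$. Explore $\mathcal C^h$, stopping after at most $(\Delta+1)n$ queries. Let $Q$ be the queried set, $\mathcal F$ the information obtained, and $D$ the set in Lemma 5.2.

*Many vertices of $K$ are close to $Q$.* Work on the $\mathcal F$-measurable event $\{|\mathcal C^h|=n,\ |D|\le n^{1-\eta}\log_2n\}$, and set $F=B(Q,2L)\cup D$. Replacing the revealed variables by independent copies produces a free field $\varphi'$ independent of $\mathcal F$.

No revealed index of scale at most $J$ affects $G\setminus F$. Hence $\varphi\ge\varphi'-2e_J\ge\varphi'-\varepsilon$ on $G\setminus F$, except with conditional probability at most $\sum_{j>J}N_jp_j\le n^{-2}$. Proposition 4.1(ii), applied to $\varphi'$ at level $h+2\varepsilon$, gives
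$$\mathbb E\big[|K\cap B(F,L)|\,\big|\,\mathcal F\big]\ge3n^{1-\eta/2}.$$
Now $|B(F,L)|\le n^{1+o(1)}$ and $|B(D,L)|\le n^{1-\eta+o(1)}$. So, with conditional probability at least $1/n$, the set $K\cap B(Q,3L)$ has at least $n^{1-\eta/2}$ vertices. Therefore
$$\mathbb P(|\mathcal C^h|=n)\le e^{-n^{1-3\eta}}+n\,\mathbb P\big(|\mathcal C^h|=n,\ |K\cap B(Q,3L)|\ge n^{1-\eta/2}\big).\tag{5.1}$$

*Few vertices close to $Q$ lie near low values of the field.* Call $z$ *deep* if $\sum_{x\in\gamma}(\varphi^{\le J}_x-\psi_0(x))^2>C_1\eta\log n$ for some geodesic $\gamma$ from $z$ of length at most $4L$.

By (2.1), $g(x,y)\le C(1+d(x,y))^{-2}$. Thus the covariance matrix along a geodesic has bounded operator norm. A Gaussian exponential moment bound and a union bound over the $n^{o(1)}$ geodesics give $\mathbb P(z\text{ deep})\le n^{-2\eta}$, for a constant $C_1$ independent of $\eta$.

Color $G$ with $b(10L)$ colors, so that vertices of one color are more than $10L$ apart. Whether $z$ is deep depends on indices of scale at most $J$ located in $B(z,5L)$. None of them is revealed before the first query in $B(z,6L)$. Revealing them just before that query shows that, for each color, the number of deep vertices in $B(Q,3L)$ is dominated by a binomial variable with parameters $n^{1+o(1)}$ and $n^{-2\eta}$. It exceeds $n^{1-\eta}$ with probability at most $e^{-n^{1-\eta}}$.

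Call $z$ *shallow* if $\sum_{x\in\gamma}(\hat\varphi_x)_-^2\le3C_1\eta\log n$ for all the above geodesics. Apply Lemma 5.2 once more, to the procedure that goes on to query all of $B(Q,7L)$. It follows that all but $n^{1-\eta+o(1)}$ vertices of $B(Q,3L)$ are shallow, except with probability at most $2e^{-n^{1-3\eta}}$.

*Conclusion.* Outside that exceptional event, the last event in (5.1) implies that the finite cluster $\mathcal C^h$ meets at least $n^{1-\eta}$ balls $B(z,4L)$ whose centers are shallow vertices of $K$ of a single color. Given $\mathcal G$, these balls form a deterministic disjoint family. By (2.4), Lemma 2.2 applies with $\rho=n^{-C\eta}$, where $C$ does not depend on $\eta$. A union bound over the colors finishes the proof. ∎

## 6 Construction of a giant cluster in polynomial growth

Throughout this section, assume (P). We first localize connections, using the merging scheme of Benjamini and Tassion [3].

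**Lemma 6.1.** *Let $h<h_*$ and $\delta>0$. There is $\sigma$ such that, for all large $L$ and all $x,y\in B(o,L/2)$,*
$$\mathbb P\big(B(x,\sigma)\leftrightarrow B(y,\sigma)\text{ in }E^{\ge h}\cap B(o,5L)\big)\ge1-\delta.$$

*Proof.* Fix $h'\in(h,h_*)$, and choose $\sigma$ with $\mathbb P(B(o,\sigma)\not\leftrightarrow\infty\text{ in }E^{\ge h'})\le\delta/3$. Let $U=B(o,5L)$. A *piece* is a component of $E^{\ge h'}\cap U$ that reaches distance $5L$ from $o$.

Let $r=\lceil(\log L)^C\rceil$, with $C$ large. By Proposition 4.1(i), with probability $1-o(1)$ every vertex of $B(o,3L)$ is within distance $r$ of a piece. By Lemma 3.3(ii), there are a type $(r+1,m)$ and a rate $\beta=L^{-o(1)}$ with $2^m=L^{o(1)}$ and $4\beta\Gamma_{h'}(r+1,m)\le h'-h$. By (2.3), all hubs of this type centered in $U$ are valid with probability $1-o(1)$. Condition on a field with both properties, and assign every vertex to a nearest piece.

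Add hubs in $T=\lceil\log_2|U|\rceil$ independent rounds of rate $\beta/T$. Put $L_k=2L-kL/T$. After round $k$, group the pieces according to their connections, and let $N_k$ count the groups having a piece that meets $B(o,L_k)$.

Suppose that at least two groups meet $B(o,L_k)$ before round $k$. For one of them, let $W$ be the set of vertices assigned to its pieces. By Lemma 2.1(iii), $\partial W$ has at least $c\sqrt L$ vertices in $B(o,L_k+\sqrt L)$. A hub at any of these joins the group to another group that meets $B(o,L_{k-1})$. No such hub is added with probability at most $\exp(-c\beta\sqrt L/T)$.

A union bound shows that, with probability $1-o(1)$, $N_k\le\max(1,N_{k-1}/2)$ for all $k$. Then all pieces meeting $B(o,L)$ are connected. Proposition 3.2 concludes the proof. ∎

**Proposition 6.2.** *The estimates (1.4) and (1.5) hold for every $h<h_*$.*

*Proof.* Proposition 4.1(i), with $S=B(o,M/2)$, gives (1.4). For (1.5), we renormalize and then use finite energy, following the general plan of [8] and [10]. Fix $\varepsilon$ with $h+4\varepsilon<h_*$.

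*Good points.* Choose a maximal set of vertices at mutual distances greater than $L/20$, called the net. Let $z(x)$ be a nearest net point to $x$. An *arm* at a net point $z$ is a path in $E^{\ge h+3\varepsilon}\cap B(z,5L)$ that starts in $B(z,\sigma)$ and has diameter at least $L/100$. Call $z$ *good* if:

* (a) $B(z,\sigma)\leftrightarrow B(z',\sigma)$ in $E^{\ge h+3\varepsilon}\cap B(z,5L)$, for each other net point $z'\in B(z,L/2)$;
* (b) all arms at $z$ are connected in $E^{\ge h+\varepsilon}\cap B(z,5L)$;
* (c) $\hat\varphi\ge-A$ on $B(z,5L)$.

Call $z$ *$\eta$-good* if it remains good when any function of supremum norm at most $\eta$ is added to both $\varphi$ and $\hat\varphi$.

We can make $z$ $\varepsilon$-good with probability as close to one as we like, by choosing first $\sigma$, then $L$, then $A$. For (a), use Lemma 6.1 at level $h+4\varepsilon$, noting that the number of points $z'$ is bounded. For (b), use uniqueness of the infinite cluster at level $h+2\varepsilon$.

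*Renormalization.* Let $L_k=100^kL$. Let $\mathcal B_k(x,\eta)$ be the event that some path from $B(x,L_k)$ to distance $10L_k$ from $x$ has no vertex $y$ with $z(y)$ $\eta$-good. It depends only on the fields in $B(x,16L_k)$.

Choose $m(k)$ with $L_k\le2^{m(k)}<2L_k$. Put $\eta_0=\varepsilon$ and $\eta_{k+1}=\eta_k-2e_{m(k)}$; these are all positive for large $L$. Let $u_k=\sup_x\mathbb P(\mathcal B_k(x,\eta_k))$.

A path realizing $\mathcal B_{k+1}(x,\eta_{k+1})$ realizes $\mathcal B_k(y,\eta_{k+1})$ and $\mathcal B_k(y',\eta_{k+1})$ for one of boundedly many pairs with $d(y,y')\ge500L_k$. The restrictions of $(\psi_j)_{j\le m(k)}$ to the two relevant balls are independent. By (2.3), $|\varphi^{>m(k)}|\le e_{m(k)}$ on such a ball, except with probability $\zeta_k=\exp(-L_k^{1/3})$. Removing the tail of the field and then restoring it gives
$$u_{k+1}\le C\big((u_k+\zeta_k)^2+2\zeta_k\big),$$
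where $C$ depends only on $G$. If $u_0$ is small and $L$ is large, induction yields $u_k\le e^{-(3/2)^k}$. Fix such parameters.

*The giant cluster.* Call $x$ *bad* if $z(x)$ is not good. With probability at least $1-Ce^{-M^c}$, every bad cluster meeting $B(o,2M)$ has diameter at most $M^{1/3}$. This event is $\mathcal G$-measurable, and we work on it.

The *hull* of such a cluster $F$ is the complement of the infinite component of $G\setminus F$. By Lemma 2.1(i), it has diameter at most $C\sqrt M$. Call a vertex *free* if it lies in none of these hulls.

The boundary of a maximal hull is free. Indeed, a boundary vertex $y$ is not bad. If it lay in another hull, then so would the connected set $F\cup\{y\}$, contradicting maximality. Consequently every path of diameter greater than $C\sqrt M$ contains a free vertex. Moreover, by Lemma 2.1(ii), any two free vertices of $B(o,M)$ are joined by a chain of free vertices in $B(o,M+C\sqrt M)$.

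By (a) and (b), consecutive vertices of such a chain have net points whose arms exist and are connected. So a single $\mathcal G$-measurable component $K$ of $E^{\ge h+\varepsilon}\cap B(o,2M)$ meets $B(z(x),\sigma)$ for every free $x\in B(o,M)$.

*Attaching the other clusters.* The distinct balls $B(z(x),L/10)$, for free $x\in B(o,M)$, split into boundedly many disjoint families. A component of $E^{\ge h}\cap B(o,M)$ of diameter at least $M/10$ meets at least $c\sqrt M$ balls of one family.

By (c) and (2.4), Lemma 2.2 applies conditionally on $\mathcal G$, with $\rho$ independent of $M$. Hence every such component is joined to $K$ in $E^{\ge h}\cap B(o,2M)$, except with probability at most $Cb(M)e^{-c\sqrt M}$. This proves (1.5). ∎

## 7 The subcritical phase

We use the decision-tree method of [16, 11], with a ghost field as in [12]. To handle the correlations, the algorithm is run with an independent copy of the long-range part of the field.

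**Lemma 7.1.** *There is $\delta_*>0$ such that, if $\mathbb P(|\mathcal C^h|\ge n)\le\delta\le\delta_*$, then, with $\eta=\delta^{1/16}$ and $N=\lceil n/\delta\rceil$,*
$$\mathbb P(|\mathcal C^{h+2\eta}|\ge N)\le3\exp(-\delta^{-1/16}).$$

*Proof.* Let $\mu=\sqrt\delta$ and $g_\mu=(2\Delta)^{-1}\sum_t(1-\mu)^tP^t$. Its row sums are at most $1/\mu$. The kernel $g-g_\mu$ is positive semidefinite, and by (2.1) its diagonal is at most $C\sqrt\mu$. Let $X,\psi,\psi'$ be independent centered Gaussian fields, where $X$ has covariance $g_\mu$ and the other two have covariance $g-g_\mu$.

Let $T(f)$ be the maximum of $\min_Af$ over connected sets $A\ni o$ of size $N$. It depends only on $f$ in $B=B(o,N)$. It is increasing and 1-Lipschitz for the supremum norm. Gaussian concentration, given $X$, yields
$$\zeta:=\mathbb P\big(T(X+\psi)-T(X+\psi')\ge\eta\big)\le\exp(-c\delta^{-1/8}).\tag{7.1}$$

Mark the vertices of $B$ independently with probability $1/N$. Given $\psi'$ and the marks, explore the clusters of the marked vertices in $\{X+\psi'\ge h\}\cap B$, revealing $X$ at $x_1,\dots,x_\tau$. This determines the event $\mathcal E$ that the cluster of $o$ contains a mark. The cluster of any given vertex contains a mark with probability at most $\delta+n/N\le2\delta$. So $\mathbb P(\mathcal E)\le2\delta$, and each vertex is revealed with probability at most $C\delta$.

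Let $F$ be bounded, increasing and Lipschitz, and put $f(X)=F(T(X+\psi))$. We claim that
$$\operatorname{Cov}(f,1_{\mathcal E})\le C\sqrt\delta\;\mathbb E\big[F'(T(X+\psi))\big].\tag{7.2}$$

Continue revealing until $B$ is exhausted, and write $X=\sum_k\xi_ku_k$ on $B$, where $\xi_k$ are the successive standardized innovations. The conditional covariances of $X$ are killed Green functions, and its conditional variances are at least $1/(2\Delta)$. Thus $0\le u_k\le Cg_\mu(x_k,\cdot)$.

Obtain $X^k$ by replacing $\xi_1,\dots,\xi_k$ with independent copies in this sum, keeping all the $u_l$. Then $X^\tau$ has the law of $X$ and is independent of $\mathcal E$. Given the first $k-1$ revelations, $X^{k-1}$ has the law of $X$, and $X^k$ is obtained from it by resampling an independent Gaussian coefficient along $u_k$.

For increasing Lipschitz $H$, the bound $\Phi(1-\Phi)\le\Phi'$ gives $\mathbb E|H(\xi)-H(\xi')|\le2\mathbb EH'(\xi)$. Telescoping therefore gives
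$$\operatorname{Cov}(f,1_{\mathcal E})\le C\sum_y\mathbb P(y\in\{x_1,\dots,x_\tau\})\sum_xg_\mu(y,x)\,\mathbb E[\partial_xf].$$
Since $\sum_x\partial_xT=1$ almost everywhere, (7.2) follows.

Now take $\lambda=\delta^{-1/8}$ and $F(t)=\exp(\lambda\min\{(t-h-\eta)_+,\eta\})-1$. Then $F'\le\lambda(F+1)$, so the right side of (7.2) is at most $(\mathbb Ef+1)/4$ for small $\delta$.

If $f>0$ and the event in (7.1) fails, then $T(X+\psi')\ge h$. In that case $\mathcal E$ has probability at least $1-e^{-1}$ over the marks. So the left side of (7.2) is at least $\frac12\mathbb Ef-e^{\lambda\eta}\zeta$. Hence $\mathbb Ef\le2$, and Markov's inequality gives the result. ∎

## 8 Denouement

*Proof of Theorem 1.1.* Let $h>h_*$ and fix $h_0\in(h_*,h)$. Choose $\delta_0$ small, and then $n_0$ with $\mathbb P(|\mathcal C^{h_0}|\ge n_0)\le\delta_0$. Define
$$\delta_{k+1}=\delta_k^2,\qquad n_{k+1}=\lceil n_k/\delta_k\rceil,\qquad h_{k+1}=h_k+2\delta_k^{1/16}.$$
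For small $\delta_0$, we have $h_k\le h$ and $n_k\le n_0\delta_k^{-2}$ for all $k$. Lemma 7.1 gives inductively
$$\mathbb P(|\mathcal C^{h_{k+1}}|\ge n_{k+1})\le3\exp(-\delta_k^{-1/16})\le\delta_{k+1}.$$
Since $n_{k+2}\le n_0\delta_k^{-8}$, this implies (1.3).

Let $h<h_*$. In case (S), sum the bound of Proposition 5.1. In case (P), suppose that $\mathcal C^h$ has diameter in $[M,2M)$. Then either $B(o,2M)$ is not connected to infinity, or the event in (1.5) occurs at scale $4M$. By Propositions 4.1(i) and 6.2, this has probability at most $Ce^{-M^c}$. Sum over dyadic $M$ and use $b(r)\le Cr^d$. ∎

*Proof of Theorem 1.2.* Proposition 6.2 gives $\bar h\ge h_*$. For $h>h_*$, Theorem 1.1 bounds the probability of a connection from $B(o,M)$ to $\partial B(o,2M)$ by $Cb(M)e^{-M^c}$. Hence $h_{**}\le h_*$. ∎

We end with the questions that this article leaves open.

**Remark 8.1.**

1) Nothing is proved at $h=h_*$. All our arguments require a change of level.

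2) Apart from the last assertion of Theorem 1.1, we have not optimized exponents. On $\mathbb Z^d$, the capacity of a finite non-critical cluster has an exponential tail [17], and regular trees can be analyzed by branching methods [1]. An exponential capacity tail on all transient transitive graphs does not follow from our estimates.

3) The fractal examples of [8] are not transitive and are not covered here. Neither is the vacant set of random interlacements, for which we have no analogue of (4.3).

## References

[1] A. Abächerli, J. Černý. Level-set percolation of the Gaussian free field on regular graphs I: Regular trees. arXiv:1909.01973.

[2] M. Aizenman, G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* 63, 1991.

[3] I. Benjamini, V. Tassion. Homogenization via sprinkling. *Ann. Inst. H. Poincaré Probab. Stat.* 53, 2017.

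[4] J. Bricmont, J. L. Lebowitz, C. Maes. Percolation in strongly correlated systems: the massless Gaussian field. *J. Stat. Phys.* 48, 1987.

[5] R. Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. *Ann. Probab.* 43, 2015.

[6] D. Contreras, S. Martineau, V. Tassion. Supercritical percolation on graphs of polynomial growth. *Duke Math. J.* 173, 2024.

[7] S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov, V. Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.

[8] A. Drewitz, A. Prévost, P.-F. Rodriguez. Geometry of Gaussian free field sign clusters and random interlacements. arXiv:1811.05970.

[9] H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo, A. Yadin. Existence of phase transition for percolation using the Gaussian free field. *Duke Math. J.* 169, 2020.

[10] H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo. Equality of critical parameters for percolation of Gaussian free field level sets. *Duke Math. J.* 172, 2023.

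[11] H. Duminil-Copin, A. Raoufi, V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. *Ann. Math.* 189, 2019.

[12] T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. *Probab. Math. Phys.* 1, 2020.

[13] T. Hutchcroft. Transience and anchored isoperimetric dimension of supercritical percolation clusters. *Electron. J. Probab.* 28, 2023.

[14] R. Lyons, Y. Peres. *Probability on Trees and Networks.* Cambridge University Press, 2016.

[15] S. Muirhead. Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition. *Ann. Probab.* 52, 2024.

[16] R. O'Donnell, M. Saks, O. Schramm, R. Servedio. Every decision tree has an influential variable. *Proc. FOCS*, 2005.

[17] C. Panagiotis, F. Severo. Analyticity of Gaussian free field percolation observables. *Comm. Math. Phys.* 396, 2022.

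[18] P.-F. Rodriguez, A.-S. Sznitman. Phase transition and level-set percolation for the Gaussian free field. *Comm. Math. Phys.* 320, 2013.

[19] Á. Timár. Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.* 141, 2013.

[20] W. Woess. *Random Walks on Infinite Graphs and Groups.* Cambridge University Press, 2000.
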